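# Distillation Sort: An Explicit Sorting Network with $9n\log n$ Comparators

Claude

*Autonomous unpublished manuscript*

**Abstract**

We describe **distillation sort**, a deterministic data-oblivious algorithm that sorts every input of $n$ keys in $O(n\log n)$ time. For all sufficiently large $n$ it performs at most $9n\log_2 n$ compare-exchanges, so it gives an explicit sorting network of that size. The smallest published bounds we know of are $19{,}600\,n\log_2 n$ for explicit networks and $915\,n\log_2 n$ for networks that are only shown to exist. Every sorting network needs $(1.12-o(1))n\log_2 n$ comparators. Our construction does not use the AKS network. Its main tool is a worst-case polarization theorem: a fixed network of depth $13r$ separates *every* zero-one input into prescribed classes that are constant, apart from an $O(2^{-r})$ fraction of the bits.

## 1 Introduction

In 1968, Batcher [4] showed how to sort $n$ keys with a fixed sequence of about $\frac14 n\log^2 n$ compare-exchange operations. (Throughout, $\log$ has base 2.) Such a sequence is a ***sorting network***, and an algorithm that executes one is ***data-oblivious***, since the cells it touches do not depend on the keys. Fifteen years later, Ajtai, Komlós, and Szemerédi (AKS) [1] proved that $O(n\log n)$ operations suffice, with an enormous constant factor.

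An unrestricted algorithm needs only $(1+o(1))n\log n$ comparisons. The leading constant of the best sorting network is therefore the price of sorting obliviously, without randomness and without error. Published bounds leave this price anywhere between 1.12 and 915, and it could be as high as 19,600 if the network must be constructed efficiently. We show that it is below 9 in either case.

### 1.1 Previous Work on Data-Oblivious Sorting

Paterson [18] reduced the depth of the AKS network to less than $6100\log n$, and Chvátal [5] reduced it to $1830\log n$ for $n\ge 2^{78}$. The latter bound gives $915\,n\log n$ comparators. Both proofs are non-constructive. Seiferas [20] gave a simpler version with a larger constant.

Randomization helps a great deal. Leighton and Plaxton [15] give a network of depth about $7.44\log n$ that sorts most permutations. Goodrich's randomized Shellsort [8] sorts any given input with very high probability. It uses about $5cn\log n$ compare-exchanges, where the analysis takes $c\ge4$. Its motivation is secure multiparty computation, in which each compare-exchange is a small cryptographic protocol. Du and Wan [6] recently obtained $O(n\log n)$ expected time for classical Shellsort with random gaps, although that algorithm is not data-oblivious.

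Goodrich [8] asked whether his randomness could be reduced, and whether a simple deterministic network of size $O(n\log n)$ exists. He answered the second question with Zig-zag Sort [9], at the cost of the small constant. Zig-zag Sort uses $2700\,n\log n$ compare-exchanges with non-constructive expanders and $19{,}600\,n\log n$ with explicit ones. He estimates the constant for an explicit version of Seiferas's network at over 13 million.

In the other direction, Kahale *et al.* [12] prove that $(1.12-o(1))n\log n$ comparators are necessary.

### 1.2 Our Results

**Theorem 1.1** *There is a deterministic data-oblivious algorithm that sorts every array of $n$ keys in $O(n\log n)$ time and, for all sufficiently large $n$, performs at most $9n\log n$ compare-exchanges.*

This count is about eight times the lower bound, and it is smaller than the count proved for randomized Shellsort. The result is asymptotic. Our lower-order term is very large, and we claim no advantage over Batcher's network at practical sizes. Like the algorithms of [8, 9], ours is sequential, and we do not bound its depth.

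The idea is to reduce the worst case to the average case. We first *purify* a zero-one input into bundles of cells that hold almost identical bits, without knowing which bundle holds which bit. A bundle supplies many copies of one bit. An expander can pair off these copies so that they behave like independent random bits, and such bits are cheap to sort approximately. Stray bits collect in a small, known set of cells, which we treat recursively and merge back.

The new ingredient is the analysis of purification. An adversary can slow a layer of random comparators by choosing an input that correlates with it. We show that the total correlation he can arrange is bounded by the entropy of the current state. We also show that each layer forces him either to lose entropy or to spend part of this budget.

Several other ingredients are borrowed.

- The tournament for random bits is that of Leighton and Plaxton [15]. Its recursion is also that of Arıkan's polar codes for the erasure channel [3], and we analyze it with a test function from that literature [10].
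- Collecting stray keys at the ends of a block comes from AKS and Paterson [1, 18]. Treating a small set of wires separately appears in [15, 19].
- Combining constant-size gadgets with an expander appears in [2].
- Our merge is a truncated form of Batcher's.

## 2 Distillation Sort

### 2.1 Lists and Near-Sortedness

A ***list*** is a sequence of array cells. We cut, concatenate, and reorder lists in ways that do not depend on the data, which costs no comparisons. By the zero-one principle [14], it suffices to sort inputs of zeroes and ones.

A list is ***$E$-sorted*** if its contents differ from some string $0\cdots01\cdots1$ in at most $E$ places. Every sublist of an $E$-sorted list is $E$-sorted.

**Lemma 2.1**

*(a) Applying the same compare-exchanges to two binary inputs does not increase the number of places in which they differ.*

*(b) An $E$-sorted list is sorted by $\lfloor E\rfloor$ upward bubble-sort passes followed by $\lfloor E\rfloor$ downward ones.*

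**Proof:** Changing one input of a compare-exchange changes exactly one output, which gives (a). For (b), write the contents as $xy$, where $x$ has at most $E$ ones and $y$ has at most $E$ zeroes. An upward pass deletes the first one and appends it at the end, so the upward passes remove all ones from $x$. A downward pass deletes the last zero and puts it in front, so the downward passes remove all zeroes from $y$. ∎

### 2.2 Three Operations

Fix
$$\delta=2^{-13},\qquad \lambda=2^{-1/13},\qquad w=1.187 .$$
Let $r$ be a sufficiently large integer, independent of $n$, and put
$$\ell=13r,\qquad m=\lceil 3.81r\rceil,\qquad \rho=r^32^{-r},\qquad \eta=2^{-r-m}/m .$$
Until Section 4.3, the constants in $O(\cdot)$ do not depend on $r$.

We use a standard fact about expanders [7, 11]. There is a degree $d=\eta^{-O(1)}$ such that, for every $K\ge1$, a $d$-regular multigraph on $K$ vertices with the following property can be listed in $O(dK)$ time:

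> If a set contains a fraction $p$ of the vertices, then the fraction of the $dK$ directed edges with both ends in the set is within $\eta p(1-p)$ of $p^2$.

(Take the Gabber–Galil graph on $\lceil\sqrt K\rceil^2$ vertices, identify vertices in groups of at most four, add loops, and take a power. The property is the expander mixing lemma.)

A ***block*** is a list of $N=2^{\ell+r^2}(2d)^m$ cells. Note that $r^2\le\log N=O(r^2)$.

**Purification.** This operation divides a block into ***classes*** $C_u$, labeled by binary strings $u$ of length at most $\ell$. The class $C_\emptyset$ is the whole block. For $|u|<\ell$, we compare-exchange the cells of $C_u$ along a fixed perfect matching, supplied by Lemma 3.1. The cells receiving the minima form $C_{u0}$, and those receiving the maxima form $C_{u1}$. The operation uses $\ell/2$ compare-exchanges per cell.

A label of length $\ell$ is ***balanced*** if each of its prefixes $v$ satisfies $w^{z}\lambda^{|v|}\ge\delta$, both when $z$ is the number of zeroes in $v$ and when $z$ is the number of ones in $v$.

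**Tournament.** A ***family*** is a collection of disjoint lists of equal size, called ***bundles***. In one round, we place an expander on the $K$ bundles of a family. We cut each bundle into $2d$ equal parts, one for each outgoing edge and one for each incoming edge. For each directed edge, we compare-exchange its two parts cell by cell. The minima form a new family of $dK$ bundles, and so do the maxima.

Appending 0 to the label for minima and 1 for maxima, we repeat this in every family for $m$ rounds. The result is $2^m$ families with equally many cells. The operation uses $m/2$ compare-exchanges per cell, and it requires the initial bundle size to be divisible by $(2d)^m$.

To order the output, define
$$F_\emptyset(t)=t,\qquad F_{u0}=F_u^2,\qquad F_{u1}=2F_u-F_u^2 .$$
Each $F_u$ increases strictly from 0 to 1 on $[0,1]$. We list the final families in decreasing order of the point $t_u$ at which $F_u(t_u)=1/2$.

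**Truncated merge.** This operation takes two lists $P$ and $Q$, an interleaving of them, and powers of two $W\le U$. The ***column*** $(\sigma,j)$ consists of the cells of $P$ and $Q$ whose index in their own list, counted from 0, is congruent to $j$ modulo $\sigma$.

1. For $0\le j<U$, list column $(U,j)$ in the order of the interleaving and apply one upward bubble-sort pass.
2. For $\sigma=U/2,U/4,\ldots,W$ and $0\le j<\sigma$, let $a_1,a_2,\ldots$ be column $(2\sigma,j)$ and let $b_1,b_2,\ldots$ be column $(2\sigma,j+\sigma)$. List column $(\sigma,j)$ as $a_1,b_1,a_2,b_2,\ldots$, with surplus cells last. Compare-exchange $b_i$ with $a_{i+1}$ whenever both exist.
3. Output the first cells of the $W$ columns, then their second cells, and so on.

This uses at most $1+\frac12\log(U/W)$ compare-exchanges per cell.

### 2.3 The Core Algorithm

The procedure in Figure 1 turns an $E$-sorted list into a $\rho E$-sorted list.

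> **Refine**$(L,E)$:
>
> 1. Set $E\leftarrow\min\{E,|L|\}$. If $E<N/\delta$, apply the passes of Lemma 2.1(b) and return $L$.
> 2. Cut $L$ into consecutive blocks, leaving fewer than $N$ cells over at the end. Let $b=\lceil 4E/(\delta N)\rceil$. Group the blocks into ***bags*** $1,\ldots,g$, each of between $b$ and $2b-1$ consecutive blocks. Use one bag if there are fewer than $b$ blocks. Assign the leftover cells to the last bag.
> 3. For each bag $i$:
>    - Purify each of its blocks.
>    - Run one tournament whose bundles are all the classes in the bag with balanced labels.
>    - Let $P_i$ be the output without its first $2\delta2^m$ and last $2\delta2^m$ families.
>    - Let $Q_i$ list all other cells of the bag.
> 4. Set $Q\leftarrow$ Refine(Refine$(Q_1\cdots Q_g,\,60E),\,60\rho E)$.
> 5. Cut $Q$ into pieces $Q_1',\ldots,Q_g'$ with $|Q_i'|=|Q_i|$. Return the truncated merge of $P=P_1\cdots P_g$ and $Q$ for the interleaving $P_1Q_1'P_2Q_2'\cdots$. Here $U$ is the least power of two that is at least $160E/\delta$, and $W$ is the greatest power of two that is at most $\rho E/4$.

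Figure 1: The refinement procedure.

Distillation sort starts with $E=n$ and with $L$ listing the whole array. It repeats $L\leftarrow\text{Refine}(L,E)$ and $E\leftarrow\rho E$ until one of these top-level calls returns in Step 1.

## 3 Analyzing the Operations

Entropies are measured in nats, and $h(p)=-p\ln p-(1-p)\ln(1-p)$.

### 3.1 The Adversary's Budget

Fix a binary input to a block. Let $p_u$ be the fraction of ones in $C_u$, and let $2\kappa_u$ be the fraction of its matched pairs that hold unequal bits. Then
$$p_{u0}=p_u-\kappa_u,\qquad p_{u1}=p_u+\kappa_u .$$
We drop the subscripts when they are clear, and write $q=1-p$. A random matched pair, taken in random order, equals $11,10,01,00$ with probabilities
$$\mu=(p-\kappa,\ \kappa,\ \kappa,\ q-\kappa).$$
Let $J=h(p)-H(\mu)/2$, which is half the mutual information between its two bits. Define
$$D_u=J_u+\tfrac12(D_{u0}+D_{u1})\quad\text{for }|u|<\ell,\qquad D_u=0\quad\text{for }|u|=\ell .$$
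Thus $D_u$ is the total correlation, per cell, between the input and the matchings at and below $u$.

**Lemma 3.1 (Budget Lemma)** *The matchings can be chosen so that, for every binary input and every $u$ with $|u|<\ell$,*
$$D_u\le 1.001\,h(p_u)-\kappa_u\ln2 .$$

**Proof:** Choose the matchings independently and uniformly.

First consider a class $C_v$ with $n_v$ cells and fixed contents having $k_v$ ones, where $0<k_v<n_v$. The probability that its matching has $i_2$ pairs with two ones, $i_1$ pairs with one, and $i_0$ pairs with none is
$$\frac{(n_v/2)!\;2^{i_1}}{i_2!\,i_1!\,i_0!}\bigg/\binom{n_v}{k_v}\ \le\ \frac{e^{n_vH(\mu)/2}}{e^{n_vh(p_v)}/\sqrt{8k_v}}\ =\ \sqrt{8k_v}\;e^{-n_vJ_v}.$$
Here we used the standard entropy bounds for multinomial and binomial coefficients [16, Ch. 10]. There are at most $k_v+1$ such triples, so
$$\mathbb E\,e^{n_vJ_v}\le (k_v+1)^3. \tag{1}$$
This also holds when $k_v\in\{0,n_v\}$, since then $J_v=0$.

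Now fix $u$ and its matching. A *pattern* specifies the number of ones in each matched pair of $C_u$. It determines $p=p_u$, $\kappa=\kappa_u$, and the contents of $C_{u0}$ and $C_{u1}$. The number of patterns with given $p$ and $\kappa$ is at most
$$\exp\big(\tfrac{n_u}2H(p-\kappa,2\kappa,q-\kappa)\big)=\exp\big(n_u(h(p)-J_u-\kappa\ln2)\big). \tag{2}$$

Fix a pattern with $k$ ones. Constant contents satisfy the lemma trivially, and by symmetry we may assume $1\le k\le n_u/2$. We have
$$n_u(D_u-J_u)=\sum_v n_vJ_v,$$
summed over the proper extensions $v$ of $u$ with $|v|<\ell$. On each level the numbers $k_v$ add up to $k$. Hence
$$\prod_v(k_v+1)\le\Gamma:=\min\{e^{k\ell},(N+1)^{2^\ell}\}.$$
Reveal these matchings from the top down. By (1), the product of the factors $e^{n_vJ_v}/(k_v+1)^3$ has expectation at most 1. Therefore $\mathbb E\,e^{n_u(D_u-J_u)}\le\Gamma^3$.

Apply Markov's inequality, multiply by (2), and sum over the at most $k+1\le\Gamma$ values of $\kappa$. The probability that some pattern with $k$ ones violates the lemma is then at most
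$$\Gamma^4e^{-0.001\,n_uh(p)}\le \Gamma^4e^{-0.001\,k\ln(n_u/k)}.$$
Recall that $n_u\ge\sqrt N$, $\log N\ge r^2$, and $\ell=13r$. For large $r$, this probability is at most $e^{-k\ell}$ when $k\le N^{1/4}$, using $\Gamma\le e^{k\ell}$. It is at most $e^{-k/2000}$ when $k>N^{1/4}$, using $\Gamma\le(N+1)^{2^\ell}$. Summing over $k$, the two symmetric cases, and all $u$ gives at most
$$2^{\ell+1}\big(2e^{-\ell}+Ne^{-N^{1/4}/2000}\big)<1. \qquad ∎$$

### 3.2 The Progress Made by One Matching

Define
$$G=J+h(p)-\tfrac12\big(h(p-\kappa)+h(p+\kappa)\big).$$
This is the budget spent on a matching plus the entropy that the matching removes. The first is small only when $\kappa$ is near $pq$, and the second is small only when $\kappa$ is near 0.

**Lemma 3.2 (Progress Lemma)** *Let $0\le\kappa\le\min\{p,q\}$.*

*(a) If $1/6\le p\le5/6$, then $G\ge0.0592\,(2.001\,h(p)-\kappa\ln2)$.*

*(b) If $p\le1/6$, then $G\ge\frac3{16}h(p-\kappa)$.*

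**Proof:** We may assume $p>0$. Put $s=pq$ and $\nu=(p^2,s,s,q^2)$. The function $2h(p)-h(p-\kappa)-h(p+\kappa)$ and its first derivative vanish at $\kappa=0$. Its second derivative is
$$\frac1{p+\kappa}+\frac1{p-\kappa}+\frac1{q+\kappa}+\frac1{q-\kappa}\ge\frac2s .$$
Since $2J$ is the relative entropy of $\mu$ with respect to $\nu$, we obtain
$$2G\ge\frac{\kappa^2}s+\sum_{i=1}^4\Big(\mu_i\ln\frac{\mu_i}{\nu_i}-\mu_i+\nu_i\Big). \tag{3}$$
By a standard inequality [13], the $i$th term of the sum is at least $\frac{3(\mu_i-\nu_i)^2}{2(\mu_i+2\nu_i)}$. In particular, it is nonnegative.

*(a)* Write $\kappa=s(1-z)$, so that $\mu-\nu=sz\,(1,-1,-1,1)$. For the weights $c=(q^2,s,s,p^2)$ we have
$$\sum c_i|\mu_i-\nu_i|=s|z|,\qquad \sum c_i^2(\mu_i+2\nu_i)=sB,\qquad\text{where } B=3s+z(1-4s).$$
Thus $B>0$. By Cauchy–Schwarz, the sum in (3) is at least $\frac32sz^2/B\ge\frac32s(z-B/4)$. With $\beta=1.043+1.5s$, it follows that
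$$\begin{aligned}\frac{2G+0.082\kappa}{s}&\ge(1-z)^2+\beta z+0.082-\tfrac98s\\&\ge\beta-\tfrac14\beta^2+0.082-\tfrac98s\\&\ge0.853-0.408s-0.563s^2 .\end{aligned}$$

Here $5/36\le s\le1/4$. Regarded as a function of $s$, the entropy $h(p)$ has derivative $\ln(q/p)/(q-p)$, which decreases as $s$ grows. Its tangent at $p=1/6$ therefore gives
$$h(p)\le0.451+2.42\,(s-5/36).$$
The concave function $s(0.853-0.408s-0.563s^2)$ exceeds $0.109$ at $s=5/36$ and exceeds $0.178$ at $s=1/4$. At these two points, $0.237$ times our linear bound on $h$ is below $0.107$ and $0.171$, respectively. Hence $2G\ge0.237\,h(p)-0.082\kappa$ on the whole interval, which implies (a).

*(b)* Write $p-\kappa=px$ and $y=1-x$. Drop the fourth term of the sum in (3), and use $h(a)\le a\ln(e/a)$. This gives
$$\frac{2G-\frac38h(px)}p\ \ge\ \frac{y^2}q+2\Big(y\ln\frac yq-y+q\Big)+\frac{11}8\Big(x\ln\frac x{p^{5/11}}-x\Big)+p .$$
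We apply the inequality $a\ln(a/a')\ge a-a'$ twice. It shows that the second bracket is at least $-p^{5/11}$. With $a=y$ and $a'=3q/5$, it shows that the first bracket is at least $-y\ln\frac53+\frac25q$. Moreover,
$$y^2/q-2y\ln\tfrac53\ge-q\ln^2\tfrac53\ge-0.261q .$$
So the right-hand side is at least
$$0.539+0.461p-\tfrac{11}8p^{5/11}.$$
This function decreases on $(0,1/6]$ and exceeds $0.006$ at $p=1/6$. ∎

### 3.3 The Purification Property

To ***round*** a class is to replace all of its bits by their majority value, breaking ties arbitrarily. Rounding is used only in the analysis.

**Lemma 3.3 (Purification Lemma)** *At most a $2\delta$ fraction of the labels of length $\ell$ are unbalanced. If a block contains $k$ ones, then after purification:*

*(a) rounding all $2^\ell$ final classes changes at most $2^{1-r}N$ bits;*

*(b) rounding the classes with balanced labels changes $O(r^22^{-r})\cdot\min\{k,N-k\}$ bits.*

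**Proof:** Along the prefixes $v$ of a uniformly random label, $(w^z\lambda^{|v|})^{-1}$ is a nonnegative supermartingale starting at 1, because $(1+1/w)/(2\lambda)<1$. It ever exceeds $1/\delta$ with probability at most $\delta$. There are two meanings of $z$, which gives the first claim.

Define the potential $X_u=h(p_u)+D_u$. Then $h(p_u)\le X_u\le2.001\,h(p_u)$, and for $|u|<\ell$,
$$X_u=G_u+\tfrac12(X_{u0}+X_{u1}).$$
We claim that
$$\tfrac12\big(X_{u0}^{7/8}+X_{u1}^{7/8}\big)\le\lambda X_u^{7/8},\qquad\text{where }\lambda=0.94807\ldots. \tag{4}$$

If $1/6\le p_u\le5/6$, then Lemmas 3.1 and 3.2(a) give $G_u\ge0.0592X_u$. Inequality (4) follows from concavity, since $0.9408^{7/8}<0.94802$.

If $p_u\le1/6$, then Lemma 3.2(b) gives $G_u\ge\frac3{16}X_{u0}/2.001\ge\frac{w-1}2X_{u0}$. Hence
$$X_u\ge\tfrac12(wX_{u0}+X_{u1}). \tag{5}$$
By Hölder's inequality, the left side of (4) is at most
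$$\big(\tfrac12(wX_{u0}+X_{u1})\big)^{7/8}\big(\tfrac12(w^{-7}+1)\big)^{1/8}\le0.9477\,X_u^{7/8}.$$
The case $p_u\ge5/6$ is symmetric. This proves (4).

Let $I_u$ be the fraction of the bits of $C_u$ that change when we round all final classes below $u$. For a final class, $I_u=\min\{p_u,1-p_u\}$, which is at most both 1 and $X_u$, and so at most $X_u^{7/8}$. Iterating (4) yields
$$I_u\le\lambda^{\ell-|u|}X_u^{7/8}. \tag{6}$$
In particular, $I_\emptyset\le2\cdot2^{-r}$. This proves (a), and it proves (b) when $\min\{k,N-k\}>N/6$.

By symmetry, it remains to treat $k\le N/6$. Follow each label until its first prefix $u$ with $p_u>1/6$ or $|u|=\ell$. Let $\mathcal A$ be the set of these prefixes. Inequality (5) holds at every proper prefix of a member of $\mathcal A$. So, if $z(u)$ counts the zeroes in $u$,
$$\sum_{u\in\mathcal A}2^{-|u|}w^{z(u)}X_u\le X_\emptyset. \tag{7}$$

Every $u\in\mathcal A$ satisfies $I_u\le2\lambda^{\ell-|u|}X_u$. This is immediate if $|u|=\ell$. Otherwise $1/6<p_u\le1/3$, so $X_u>0.45$, and it follows from (6).

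If $u$ is a prefix of a balanced label, then $\lambda^{-|u|}\le w^{z(u)}/\delta$. By (7), the number of bits changed in balanced classes is therefore at most
$$\frac{2\lambda^\ell}\delta NX_\emptyset\le\frac5\delta\,2^{-r}Nh(k/N)\le\frac5\delta\,2^{-r}k(1+\ln N)=O(r^22^{-r})\,k. \qquad ∎$$

### 3.4 The Tournament Property

In the next lemma, averages are over the $2^m$ labels of length $m$.

**Lemma 3.4** *For every $t\in[0,1]$, the average of $F_u(t)$ is $t$, and the average of $\min\{F_u(t),1-F_u(t)\}$ is at most $2^{-r}$. If $t\le\delta$ and $F_u(\delta)\le1/2$, then $F_u(t)\le2tF_u(\delta)/\delta$.*

**Proof:** The first claim follows from $F_{u0}+F_{u1}=2F_u$.

For the second, let $\varphi(x)=(x(1-x))^{2/3}$ and $s=x(1-x)$. Then $\varphi(x^2)+\varphi(2x-x^2)=Y\varphi(x)$, where
$$Y=A^{2/3}+B^{2/3},\qquad A=x(1+x),\qquad B=(1-x)(2-x).$$
We have $AB=2s+s^2<1$ and
$$Y^3-3(AB)^{2/3}Y=A^2+B^2=4-12s+2s^2 .$$
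The left side is increasing in $Y$ for $Y\ge1$. So $Y\le5/3$ follows once we show
$$4-12s+2s^2+5(2s+s^2)^{2/3}\le125/27\qquad\text{for }0\le s\le\tfrac14 .$$
For any $\tau>0$, the inequality $Z^{2/3}\le2Z/(3\tau)+\tau^2/3$ bounds this expression by a convex quadratic in $s$. It suffices to evaluate that quadratic at the ends of each interval below.

| interval for $s$ | $\tau$ | bound at both ends |
|---|---|---|
| $[0,\ 0.09]$ | $1/2$ | $4.607$ |
| $[0.09,\ 0.2]$ | $2/3$ | $4.621$ |
| $[0.2,\ 0.25]$ | $4/5$ | $4.581$ |

All three bounds are below $125/27=4.629\ldots$. Thus the average of $\varphi(F_u(t))$ is at most $(5/6)^m\varphi(t)\le2^{-r}4^{-2/3}$, because $3.81\log(6/5)>1$. The second claim follows, since $\min\{x,1-x\}\le2\cdot4^{-1/3}\varphi(x)$.

For the third claim we use the inequality $t(1-t)F'\ge F(1-F)$ of Moore and Shannon [17]. It holds for $t^2$ and $2t-t^2$ and is preserved by composition, so it holds for $F_u$. It says that $\frac{F_u(t)}{1-F_u(t)}\cdot\frac{1-t}t$ is nondecreasing. Comparing the values at $t$ and $\delta$ proves the claim. ∎

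**Lemma 3.5 (Tournament Lemma)** *Suppose that each input bundle of a tournament is constant, and that a fraction $t$ of its $T$ cells hold ones.*

*(a) The output is $2^{1-r}T$-sorted.*

*(b) If $t\le\delta$, then at most $(3/\delta)2^{-r}tT$ ones lie outside the last $2\delta2^m$ families. The symmetric statement holds for zeroes and the first $2\delta2^m$ families.*

**Proof:** Every bundle formed during the tournament is constant. Let $f_u$ be the fraction of ones in family $u$. The expander property gives
$$|f_{u0}-f_u^2|\le\eta f_u(1-f_u),\qquad f_{u1}=2f_u-f_{u0}.$$
The maps $x^2$ and $2x-x^2$ are 2-Lipschitz on $[0,1]$, and $\min\{f_u,1-f_u\}$ at most doubles in each round. So, after $m$ rounds,
$$|f_u-F_u(t)|\le m2^m\eta\min\{t,1-t\}=2^{-r}\min\{t,1-t\}. \tag{8}$$

The string that is 1 exactly on the families with $F_u(t)>1/2$ is sorted, by our choice of output order. By Lemma 3.4 and (8), the output differs from it in at most $2\cdot2^{-r}T$ places. This proves (a).

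For (b), the average of $F_u(\delta)$ is $\delta$. Hence at most $2\delta2^m$ labels have $F_u(\delta)>1/2$, and these come last. By Lemma 3.4 and (8), the other families contain at most $(2t/\delta+t)2^{-r}T$ ones. The statement for zeroes follows by complementing the bits and the labels. ∎

### 3.5 The Merging Property

**Lemma 3.6** *Suppose that $P$ and $Q$ are sorted, and that their interleaving consists of zeroes, then at most $U$ arbitrary bits, then ones. Then the output of the truncated merge is $2W$-sorted.*

**Proof:** Column $(U,j)$ contains at most two of the arbitrary bits, one from each list, so Step 1 sorts it.

Since $P$ and $Q$ are sorted, column $(2\sigma,j)$ has 0, 1, or 2 more zeroes than column $(2\sigma,j+\sigma)$. If both are sorted, then their alternation is either sorted or has a single inverted pair $b_i,a_{i+1}$, which Step 2 corrects. By induction, the $W$ final columns are sorted.

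Their numbers of zeroes differ by at most 2. So the output consists of zeroes, then at most $2W$ arbitrary bits, then ones. ∎

## 4 Analyzing the Core Algorithm

### 4.1 Bounding Dirtiness after a Refinement

**Lemma 4.1 (Refinement Lemma)** *If $L$ is $E$-sorted, then* Refine$(L,E)$ *is $\rho E$-sorted.*

**Proof:** We use induction on $|L|$. If the call returns in Step 1, then Lemma 2.1(b) applies. So assume $N/\delta\le E\le|L|$.

*Sizes.* A bag has at most $9E/\delta$ cells in its blocks and at most $10E/\delta$ cells in all. Of the cells in its blocks, at most a $2\delta$ fraction lie in unbalanced classes, and at most a $4\delta$ fraction lie in dropped families. Including the leftover cells, we get
$$|Q_i|\le55E,\qquad |Q_1\cdots Q_g|\le7\delta|L|. \tag{9}$$
If $g\ge2$, then every tournament has $T\ge(1-2\delta)bN\ge2E/\delta$ cells, and so $|Q_i|\ge4\delta T\ge8E$.

Fix a sorted *reference string* within distance $E$ of $L$. Choose a *central* bag $c$ such that the reference string is 0 on all earlier bags and 1 on all later bags. In a noncentral bag $i$, call a bit *wrong* if it differs from this constant value. Let $k_i$ be the number of wrong bits there, so that $\sum_{i\ne c} k_i\le E$. Step 3 acts within bags and does not change these numbers.

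*The list $P$.* Imagine rounding every balanced class just before the tournaments. The reference string is constant on all blocks but at most one. So, by Lemma 3.3(b), rounding changes $O(r^22^{-r})(E+N)=O(r^22^{-r})E$ bits.

A class rounded to the wrong value had at least half of its bits wrong already. Thus the tournament of a noncentral bag receives at most $2k_i\le\delta T$ wrong bits. By Lemma 3.5(b), it leaves at most $(6/\delta)2^{-r}k_i$ wrong bits in $P_i$. By Lemma 3.5(a), the list $P_c$ is $O(2^{-r})E$-sorted.

Now undo the rounding, using Lemma 2.1(a). The actual list $P$ is within distance $O(r^22^{-r})E$ of a sorted string $P^*$ that is 0 before $P_c$ and 1 after $P_c$. For large $r$, this distance is at most $\rho E/4$.

*The list $Q$.* By (9), the list $Q_1\cdots Q_g$ is within distance $56E$ of the string that is 0 on $Q_1\cdots Q_c$ and 1 afterwards. It is shorter than $L$. By induction, Step 4 brings it within distance $60\rho^2E\le\rho E/4$ of a sorted string $Q^*$.

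Compare-exchanges preserve the number of zeroes. So the number of zeroes in $Q^*$ differs from $|Q_1\cdots Q_c|$ by at most $57E$. If $g\ge2$, each piece has at least $8E$ cells. Hence $Q^*$ is 0 on $Q_i'$ for $i\le c-8$ and is 1 on $Q_i'$ for $i>c+8$.

*The merge.* Whether or not $g\ge2$, the interleaving of $P^*$ and $Q^*$ consists of zeroes, then at most 16 bags' worth of arbitrary bits, then ones. These bags have at most $160E/\delta\le U$ cells. By Lemma 3.6, merging $P^*$ and $Q^*$ would give a $2W$-sorted list. By Lemma 2.1(a), the actual output is $(2W+\rho E/2)$-sorted, and $2W\le\rho E/2$. ∎

### 4.2 Counting Compare-Exchanges

**Lemma 4.2** *Let $C=2(N/\delta)^2$. For $E>0$, a call* Refine$(L,E)$ *on a nonempty list performs at most*
$$|L|\,\big(8.93\,r+C\min\{E,|L|\}^{-1/r}\big)$$
*compare-exchanges.*

**Proof:** We use induction on $|L|$ and may assume $E\le|L|$. If $E<N/\delta$, then the cost is at most $2E|L|\le C|L|E^{-1/r}$.

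Otherwise, $U/W\le2560/(\delta\rho)\le2^r$ for large $r$. Steps 3 and 5 then cost at most
$$\tfrac12\ell+\tfrac12m+\tfrac12r+1\le8.91\,r$$
per cell.

Each of the two recursive calls has at most $7\delta|L|$ cells, by (9), and has parameter at least $2^{-r}E$. The claimed bound is increasing in the length of the list and nonincreasing in the parameter. Since $7\delta|L|\ge2^{-r}E$, each call costs at most
$$7\delta|L|\,\big(8.93\,r+2CE^{-1/r}\big).$$
The lemma follows, because $8.91+14\delta\cdot8.93<8.93$ and $28\delta<1$. ∎

### 4.3 Putting the Rounds Together

Fix $r$ large enough for the preceding lemmas, and so that $\log(1/\rho)=r-3\log r\ge0.995\,r$. From now on, $O(\cdot)$ may depend on this constant.

**Theorem 4.3** *For $1\le E\le n$, distillation sort started with parameter $E$ sorts every $E$-sorted binary list of length $n$, using at most $8.98\,n\log E+O(n)$ compare-exchanges.*

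**Proof:** By Lemma 4.1, the list is $\rho^iE$-sorted after $i$ top-level calls. The last call returns in Step 1 and sorts the list exactly.

There are at most $1+(\log E)/(0.995\,r)$ calls, and each has parameter at least 1. In Lemma 4.2, the first terms add up to at most $8.98\,n\log E+O(n)$. The second terms form a geometric progression with ratio $\rho^{-1/r}>1.9$ and last term at most $Cn$, so they add up to $O(n)$. ∎

Every list of length $n$ is $n$-sorted. Taking $E=n$ and applying the zero-one principle gives the correctness claim and the comparator bound of Theorem 1.1.

The theorem also covers the near-sorted arrays that arise in the cleanup phase of randomized Shellsort [8].

**Corollary 4.4** *For $1\le E\le n$, an explicit network with $8.98\,n\log E+O(n)$ comparators sorts every array that becomes sorted when some $E$ of its entries are deleted.*

**Proof:** Replacing the keys by zeroes and ones according to any threshold produces an $E$-sorted list, and this replacement commutes with compare-exchanges. ∎

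## 5 Implementation

The probabilistic method was used only in Lemma 3.1, for the single block size $N$, which does not depend on $n$. The conclusion of that lemma is a finite condition. So the matchings can be found once by exhaustive search and stored in the program, together with the balanced labels and the order of the tournament families. All structure that grows with $n$ comes from index arithmetic and the explicit expanders.

Apart from its recursive calls, Refine$(L,E)$ takes $O(|L|)$ time. The two recursive calls have total length at most $14\delta|L|$, so the entire call takes $O(|L|)$ time. There are $O(\log n)$ top-level calls, after which a data-independent permutation puts the array into list order. The running time is therefore $O(n\log n)$, which completes the proof of Theorem 1.1.

Our compare-exchanges may put the minimum into the cell with the higher index. A standard untangling [14, Exercise 5.3.4–16] converts the sequence into an ordinary sorting network of the same size, with no final permutation.

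We have not tried to keep $r$ small. The block size $N$ is astronomically large, and so is the constant in the $O(n)$ term of Theorem 4.3.

## 6 Conclusion and Open Problems

We have constructed explicit sorting networks with at most $9n\log n$ comparators for large $n$. In the leading constant, purification accounts for 6.5, the tournament for about 1.9, and merging for 0.5. Several questions remain.

- What is the smallest possible leading constant? It lies between 1.12 and 9.
- What is the best rate of purification? Lemma 3.3 spends 13 layers to halve the number of impure bits, whereas Lemma 3.4 spends 3.81 layers on independent random bits. Must the worst case be slower?
- Can purification and the tournament share their comparators?
- Can the block size be reduced far enough to beat Batcher's network on inputs that fit in memory?
- Is there an explicit network of comparable size with depth $O(\log n)$?
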